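\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\pf}[1]{\langle\!\langle #1 \rangle\!\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remarks}[thm]{Remarks}

\begin{document}
\title[Infinitely many forms with good reduction]{On simple algebraic groups having infinitely many forms with good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the Geometric Finiteness Conjecture for algebraic groups
with good reduction, which grew out of the study of division algebras
with the same maximal subfields. It fails for every Killing--Cartan
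type except $A_1$, over every local field of characteristic zero and
over every algebraically closed field of characteristic zero other
than $\overline{\Q}$. The examples come from an explicit quaternion
algebra $D$ over the function field of a product of three elliptic
curves. Over $\C$, the elements that are reduced norms from $D$ in
every completion form infinitely many classes modulo global reduced
norms. So the geometric case of the Properness Conjecture is also
false, already for $\mathrm{SL}_{1,D}$.
\end{abstract}

\maketitle

\section{Introduction}\label{S:I}

A reductive group $G$ over a field $K$ has {\it good reduction} at a
discrete valuation $v$ if $G \times_K K_v$ is the generic fiber of a
reductive group scheme over the valuation ring of $K_v$. Given a
normal geometrically integral variety $Y$ over a field $k$, let $V(Y)$
be the set of valuations of $K = k(Y)$ attached to the prime divisors
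of $Y$. This paper concerns the following property of a reductive
$K$-group $G$:

\vskip2mm

\noindent (*) \ \parbox[t]{11.5cm}{\it Up to $K$-isomorphism, only
finitely many $K$-forms of $G$ have good reduction at all $v \in V(Y)$.}

\vskip2mm

\noindent Interest in (*) comes from the question of how far a
division algebra is determined by its maximal subfields. A.~Rapinchuk
and I.~Rapinchuk \cite{RR1} approached that question through
ramification. Quaternion algebras with the same maximal subfields
differ by an unramified Brauer class, so it remains to bound the
unramified classes. In this way they obtained a finiteness theorem for
certain curves over fields with finitely generated absolute Galois
group (\cite{RR1}, Cor.~4.8). The method later gave the finiteness of
the genus of any division algebra over a finitely generated field
\cite{CRR1}. For a simple algebraic group, maximal tori replace
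maximal subfields. Groups with the same maximal tori have good
reduction at the same places (\cite{CRR2}, Thm.~1.1, and \cite{R},
Thm.~1.5), so properties like (*) are the main route to finiteness
theorems for such groups.

The {\it Geometric Finiteness Conjecture} (\cite{R}, \S 1; cf.\
\cite{RR2}) asserts that (*) holds whenever $k$ has characteristic
zero and is of type (F), i.e.\ has finitely many extensions of each
degree. Algebraically closed fields, $\R$ and $p$-adic fields are of
type (F). The conjecture is known for inner forms of type $A_n$. It is
also known for spinor groups, certain unitary groups and groups of
type $G_2$ when $Y$ is a curve or, by a recent result, a smooth surface
over a $p$-adic field with $p$ odd (\cite{R}, Thm.~1.4). Under the
same hypotheses on $k$, the companion {\it Properness Conjecture}
(\cite{R}, \S 1) asserts that the map
\begin{equation}\label{E:I-1}
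H^1(K , G) \longrightarrow \prod_{v \in V(Y)} H^1(K_v , G)
\end{equation}
has finite fibers. This is known for tori.

We show that both conjectures are false. Our first result determines
the types for which the Geometric Finiteness Conjecture fails.

\vskip2mm

\noindent {\bf Theorem A.} {\it Let $k$ be a field of characteristic
zero that contains either a local field or an algebraically closed
field not algebraic over $\Q$. There is a product $X$ of three elliptic
curves over $k$ with the following property. Fix a Killing--Cartan type
other than $A_1$. Set $Y = X \times \mathbb{G}_m$ if the type is $C_n$
with $n$ odd, and $Y = X$ otherwise. Then there are infinitely many
pairwise non-isomorphic absolutely almost simple simply connected
$k(Y)$-groups of this type, all inner forms of one another, having good
reduction at every $v \in V(Y)$. If $k$ is algebraically closed, they
become isomorphic over $k(Y)_v$ for every $v \in V(Y)$.}

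\vskip2mm

The groups of type $A_n$ in the theorem are outer forms. Since all
forms of type $A_1$ are inner, that exception is necessary. The
theorem also shows that the result of \cite{R} on $p$-adic surfaces
cannot be extended to threefolds, over any $p$-adic field.

All of these groups are built from one quaternion algebra. Over a
global field, an element that is a reduced norm in every completion is
a reduced norm. Our second result shows that over the function field
of a threefold this principle can fail by an infinite group.

\vskip2mm

\noindent {\bf Theorem B.} {\it Let $k$ be as in Theorem A. There are a
product $X$ of three elliptic curves over $k$, a central quaternion
division algebra $D$ over $K = k(X)$, and an infinite set $\Lambda
\subset K^{\times}$ such that}

\vskip1mm

{\rm (i)} {\it the elements of $\Lambda$ are pairwise distinct modulo
$\Nrd(D^{\times})$;}

{\rm (ii)} {\it for every discrete valuation $v$ of $K$ trivial on $k$,
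the algebra $D$ is unramified at $v$, and each $\lambda \in \Lambda$ is
the product of a $v$-adic unit and a reduced norm from $D \otimes_K K_v$;}

{\rm (iii)} {\it if $k$ is algebraically closed, each $\lambda \in
\Lambda$ is a reduced norm from $D \otimes_K K_v$ for every such $v$.}

\vskip2mm

Thus, for algebraically closed $k$, the kernel of (\ref{E:I-1}) is
infinite for $G = \mathrm{SL}_{1,D}$. It is also infinite for an adjoint
group of each type other than $A_1$ (Corollary \ref{C:A-1}).

The closest earlier work concerns algebraic cycles. Schoen \cite{Sch}
found the first varieties with infinite Chow groups modulo a prime.
Rosenschon and Srinivas \cite{RS} found examples over $p$-adic fields,
for some odd primes. Totaro \cite{To} treated all primes, including $2$,
for a very general complex abelian threefold, and Diaz \cite{Di} did so
for very general products of elliptic curves. Over $\C$, the failure of
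(*) for type $G_2$ and the split types containing it can be deduced
from \cite{To}, because every class in $H^3(K , \Z/2)$ is a symbol when
$K$ is a $C_3$-field. We have not seen this consequence stated.
However, those theorems give no control over the entries of the
symbols. The groups $\mathrm{SL}_{1,D}$, the unitary groups and the
symplectic groups in our theorems require infinitely many unramified
symbols with entries in common. We construct them explicitly, by an
elementary argument that does not use the results just quoted and that
also works over $\R$ and $\Q_p$. Two of its ideas are borrowed.
Producing cycles from isogenies and separating them by Galois
conjugation goes back to Nori \cite{No}. Proving that a symbol on a
product of elliptic curves is nonzero by degeneration is due to Gabber
(appendix to \cite{CT2}).

Theorem B is proved in \S \ref{S:B}, and Theorem A is deduced from it in
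\S \ref{S:A}. We do not settle the analog of (*) for finitely generated
fields, nor the finiteness of the set of groups with given maximal tori
(see Remarks \ref{R:A}).

\vskip2mm

\noindent {\bf Notations and conventions.} Base fields have
characteristic zero, and $\bar{k}$ is an algebraic closure of $k$. We
write $H^n(F)$ for $H^n(F , \Z/2)$, and $(a_1, \ldots , a_n) \in H^n(F)$
for the symbol of $a_1, \ldots , a_n \in F^{\times}$. The notation
$(a , b)$ also stands for the corresponding quaternion algebra. The
Pfister form $\langle 1 , -a_1 \rangle \otimes \cdots \otimes \langle 1
, -a_n \rangle$ is denoted by $\pf{a_1, \ldots , a_n}$.

\section{Preliminaries}\label{S:P}

We use the following standard facts.

\vskip1mm

\noindent (S1) We have $(a,b,c) = 0$ if and only if $c$ is a reduced
norm from $(a,b)$, if and only if $\pf{a,b,c}$ is isotropic (\cite{MS},
Thm.~12.2). Isometric Pfister forms have equal symbols (\cite{GMS},
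Part I, \S 18).

\vskip1mm

\noindent (S2) For a discrete valuation $v$ and $v$-adic units $a, b$,
the residue of $(a,b,c)$ at $v$ is $v(c) \cdot (\bar{a} , \bar{b})$. A
class in $H^3(F(t_1 , t_2))$ with zero residue along each prime divisor
of $\mathbb{A}^2_F$ comes from $H^3(F)$ (apply \cite{GMS}, Part I,
\S 9, to one variable at a time). If $X$ is smooth and projective over
$k$, a class in $H^3(k(X))$ with zero residue at all $v \in V(X)$ has
zero residue at every discrete valuation trivial on $k$ (\cite{CT1},
Thm.~4.1.1).

\vskip1mm

\noindent (S3) A Pfister neighbor is isotropic if and only if its
Pfister form is. Two $n$-fold Pfister forms that are isotropic over the
same field extensions are isometric (\cite{Lam}, Ch.~X, \S 4).

\vskip1mm

\noindent (S4) Let $F$ have transcendence degree $\leqslant d$ over an
algebraically closed field. Then quadratic forms over $F$ of dimension
$> 2^d$ are isotropic, and $H^n(F) = 0$ for $n > d$.

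\vskip2mm

For $A \in k \setminus \{\pm 2\}$, consider the elliptic curves
$$
E(A) \colon \ z^2 = u + u^{-1} + A, \qquad\qquad
E'(A) \colon \ y^2 = x\left((x - A)^2 - 4\right).
$$
A Weierstrass equation for $E(A)$ is $(uz)^2 = u(u^2 + Au + 1)$. Its
origin $O$ is the point $u = \infty$, and the point $T$ where $u = 0$
has order two. We have $\mathrm{div}(u) = 2(T) - 2(O)$, and the polar
divisor of $z$ is $(T) + (O)$. The curve $E'(A)$ is the quotient of
$E(A)$ by $\langle T \rangle$, and
\begin{equation}\label{E:P-1}
j(E(A)) = \frac{256(A^2 - 3)^3}{A^2 - 4}, \qquad
j(E'(A)) = \frac{16(A^2 + 12)^3}{(A^2 - 4)^2}.
\end{equation}

\begin{lemma}\label{L:P-1}
{\rm (i)} If $E$ is an elliptic curve over $k$ and $R \in E(k)$ has
order $8$, then for some $A \in k$ there is a $k$-isomorphism $E \simeq
E(A)$ taking $4R$ to $T$.

{\rm (ii)} If $\psi \colon E(B) \to E(A)$ is a $k$-isogeny of odd degree
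with $\psi(T) = T$, then $\psi^*u / u$ is a square in $k(E(B))$.
\end{lemma}
\begin{proof}
(i): Write $E$ as $\eta^2 = \xi(\xi^2 + a\xi + b)$ with $4R = (0,0)$.
The duplication formula is
$$
\xi(2P) = \left( \frac{\xi(P)^2 - b}{2\eta(P)} \right)^2.
$$
For $P = R$ it gives $\xi(2R) = d^2$ with $d \in k$, and for $P = 2R$ it
gives $b = d^4$. Now substitute $\xi = d^2u$ and $\eta = d^3uz$.

(ii): The divisor $\psi^*((T) - (O))$ has degree zero, and the sum of
its points is $(\deg \psi) T = T$. So it equals $(T) - (O) +
\mathrm{div}(g)$ with $g \in k(E(B))^{\times}$, and $\psi^*u = cug^2$
with $c \in k^{\times}$. On each of the two curves, the equation
$z^2 = u(1 + Au^{-1} + u^{-2})$, or its analog for $B$, shows that $u$
is a square in the completion at $O$. Since $\psi(O) = O$, the constant
$c$ is a square in that completion, hence in $k$.
\end{proof}

\begin{lemma}\label{L:P-2}
Let $F$ be an extension of $k$, and let $u \in F^{\times}$, $z \in F$
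satisfy $z^2 = u + u^{-1} + A$. Then $(u , x) = 0$ over $F(E'(A))$.
\end{lemma}
\begin{proof}
We have
$$
u(z^2 - x) = u^2 + (A - x)u + 1 = \left(u + \frac{A - x}{2}\right)^2 -
x\left(\frac{y}{2x}\right)^2,
$$
so $u$ is a quotient of two nonzero values of the form $\langle 1 , -x
\rangle$.
\end{proof}

Given $A_0, A_1, A_2 \in k \setminus \{\pm 2\}$, we set
\begin{equation}\label{E:P-2}
X = E(A_1) \times E(A_2) \times E'(A_0),
\end{equation}
with coordinates $(u_1 , z_1)$, $(u_2 , z_2)$ and $(x , y)$ on the three
factors. In the next lemma the valuation may have any rank.

\begin{lemma}\label{L:P-3}
Suppose that $\bar{k}$ has a valuation $\omega$ such that
\begin{equation}\label{E:P-3}
\omega(2) = 0, \quad \omega(A_1) < 0, \quad \omega(A_2) < 0, \quad
\omega(A_0 - 2) > 0.
\end{equation}
Then $(u_1 , u_2 , x) \neq 0$ in $H^3(\bar{k}(X))$.
\end{lemma}
\begin{proof}
Let $\mathfrak{k}$ be the residue field of $\omega$. Give $\bar{k}(u_1 ,
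u_2 , x)$ the Gauss extension of $\omega$, and let $M$ be its
henselization. The residue field of $M$ is $\mathfrak{k}(u_1 , u_2 , x)$.
The element $u_i + u_i^{-1} + A_i$ is the product of $A_i$, which is a
square in $\bar{k}$, and a unit with residue $1$. So it is a square in
$M$, and $\bar{k}(X)$ embeds in $M(y)$.

The element $y^2$ is a unit of $M$ with residue $x^2(x - 4)$. Hence
$M(y)$ has residue field $\mathfrak{k}(u_1 , u_2 , r)$, where $x = r^2 +
4$. As $r^2 + 4$ is not a square in $\mathfrak{k}(r)$, the form $\pf{u_1
, u_2 , r^2 + 4}$ is anisotropic over this field, by Springer's theorem
applied to $u_1$ and $u_2$. A diagonal form with unit coefficients and
anisotropic reduction is anisotropic. So $\pf{u_1 , u_2 , x}$ is
anisotropic over $M(y)$, and the lemma follows from (S1).
\end{proof}

\section{Proof of Theorem B}\label{S:B}

The proof has two parts. Theorem \ref{T:B-1} constructs $X$, $D$ and
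$\Lambda$ from certain data in $k$, and Proposition \ref{P:B-1} finds
such data in the fields of Theorem B. For $A_1, A_2, B \in k$, put
$$
P_B(m) = (A_1^2 - 4)m^2 - (2A_1A_2 + 4B)m + A_2^2 - 4.
$$
The equation $P_B(m) = 0$ can also be written as
\begin{equation}\label{E:B-1}
4Bm = (mA_1 - A_2)^2 - 4 - 4m^2.
\end{equation}

\begin{defn}\label{D:B-1}
A field $k$ is {\it admissible} if there are $A_0, A_1, A_2 \in k
\setminus \{0 , \pm 2\}$ and an infinite set $\cB \subset k \setminus
\{\pm 2\}$ such that

\vskip1mm

(a) $A_1$ is transcendental over $\Q(A_0 , A_2)$, and $\bar{k}$ has a
valuation satisfying (\ref{E:P-3});

(b) for each $B \in \cB$ there is a $k$-isogeny $E(B) \to E(A_0)$ of odd
degree taking $T$ to $T$;

(c) for each $B \in \cB$ there is $\kappa_B \in k$ with $P_B(\kappa_B^2)
= 0$.
\end{defn}

Any extension of an admissible field is admissible, with the same data.
Removing at most one element from $\cB$, we will always assume that
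$-A_2 \notin \cB$.

\begin{thm}\label{T:B-1}
Let $k$ be admissible, let $X$ be given by {\rm (\ref{E:P-2})}, and fix
$B_0 \in \cB$. Then the assertions of Theorem B hold for
$$
D = (u_1u_2 , x) \quad \text{and} \quad \Lambda = \left\{ \lambda_B :=
\frac{z_2 - \kappa_B z_1}{z_2 - \kappa_{B_0} z_1} \ : \ B \in \cB
\right\}.
$$
Moreover, the symbols $(u_1u_2 , x , \lambda_B)$ are pairwise distinct in
$H^3(\bar{k}(X))$.
\end{thm}

Let $\Omega$ be the algebraic closure of $\Q(A_0 , A_2)$ in $\bar{k}$.
The $j$-invariant of a curve isogenous to $E(A_0)$ lies in $\Omega$, so
$\cB \subset \Omega$ by (b) and (\ref{E:P-1}). A root $m$ of $P_B$ is
nonzero, because $A_2^2 \neq 4$. By (\ref{E:B-1}), $A_1$ is algebraic
over $\Omega(m)$, so $m \notin \Omega$. In particular $m^2 \neq 1$. We
set
$$
f_m(u_1 , u_2) = u_2 + u_2^{-1} + A_2 - m(u_1 + u_1^{-1} + A_1).
$$
On $X$ we have $f_{\kappa^2} = (z_2 - \kappa z_1)(z_2 + \kappa z_1)$. The
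first lemma says that $D$ splits where this function vanishes.

\begin{lemma}\label{L:B-1}
Let $B \in \cB$, $\kappa = \kappa_B$ and $m = \kappa^2$. Let $F$ be an
extension of $k$, and let $u_1 , u_2 \in F^{\times}$ be elements, not
both algebraic over $k$, with $f_m(u_1 , u_2) = 0$. Then $(u_1u_2 , x) =
0$ over $F(E'(A_0))$.
\end{lemma}
\begin{proof}
Put $w = u_1u_2$ and
$$
U = u_2 - mu_1^{-1} = u_2(1 - mw^{-1}), \qquad
W = u_2^{-1} - mu_1 = u_2^{-1}(1 - mw).
$$
Then
$$
U + W = mA_1 - A_2, \qquad UW = 1 + m^2 - m(w + w^{-1}).
$$
By (\ref{E:B-1}),
$$
(U - W)^2 = (U + W)^2 - 4UW = 4m(w + w^{-1} + B).
$$
So $(w , (U - W)/2\kappa)$ is an $F$-point of $E(B)$.

The element $w$ is transcendental over $k$. Otherwise $U$ and $W$ would
be algebraic over $k$. Since $m^2 \neq 1$, one of $1 - mw^{-1}$ and $1 -
mw$ is nonzero, so $u_2$, and then $u_1$, would be algebraic too.

Our point therefore defines an embedding $k(E(B)) \hookrightarrow F$.
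Apply the isogeny in (b). By Lemma \ref{L:P-1}(ii), we get an $F$-point
$(u , z)$ of $E(A_0)$ with $u \in w{F^{\times}}^2$. Then $(w , x) = (u ,
x) = 0$ by Lemma \ref{L:P-2}.
\end{proof}

For $\kappa \in \bar{k}$, let
$$
\gamma_{\kappa} = (u_1u_2 , \: x , \: z_2 - \kappa z_1) \in
H^3(\bar{k}(X)).
$$

\begin{lemma}\label{L:B-2}
If $\kappa = \kappa_B$ with $B \in \cB$, then $\gamma_{\kappa} +
\gamma_{-\kappa} = (u_1 , u_2 , x)$. In particular, $\gamma_{\kappa} \neq
\gamma_{-\kappa}$.
\end{lemma}
\begin{proof}
Let $m = \kappa^2$ and $F_0 = \bar{k}(E'(A_0))$. The class
$\gamma_{\kappa} + \gamma_{-\kappa} + (u_1 , u_2 , x)$ is the image of
$$
\delta = (u_1u_2 , x , f_m) + (u_1 , u_2 , x) \in H^3(F_0(u_1 , u_2)).
$$
We compute the residues of $\delta$ on the affine plane over $F_0$ with
coordinates $u_1 , u_2$. Here $x$ is a constant, so the only divisors to
consider are the two axes and the components of $f_m = 0$.

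A component of $f_m = 0$ comes from an integral curve over $\bar{k}$. If
$F$ is the function field of that curve, the residue field is
$F(E'(A_0))$. The functions $u_1 , u_2$ are units along the component,
so the residue of $\delta$ is a multiple of $(u_1u_2 , x)$. It vanishes
by Lemma \ref{L:B-1}.

Since $-1$ is a square in $F_0$, symbols are symmetric and $(u_i , u_i) =
0$. Hence $(u_1u_2 , u_i) = (u_1 , u_2)$, and
$$
\delta = (u_1u_2 , \: x , \: u_if_m) \qquad \text{for } i = 1, 2.
$$
The function $u_1f_m$ restricts to $-m$ on the axis $u_1 = 0$, and
$u_2f_m$ restricts to $1$ on the axis $u_2 = 0$. Both constants are
nonzero squares, so the residues along the axes vanish.

By (S2), $\delta$ comes from $H^3(F_0)$, which is zero by (S4). This
proves the formula. The last assertion follows from Lemma \ref{L:P-3}.
\end{proof}

\begin{lemma}\label{L:B-3}
Let $B , B' \in \cB$ be distinct, and let $\kappa = \kappa_B$, $\kappa' =
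\kappa_{B'}$. There is an automorphism of $\bar{k}$ that fixes
$\Omega(A_1 , \kappa')$ pointwise and takes $\kappa$ to $-\kappa$.
\end{lemma}
\begin{proof}
Put $m = \kappa^2$ and $m' = \kappa'^2$. It is enough to show that $m$ is
not a square in $\Omega(A_1 , m , \kappa')$. We regard $A_1$ as a
variable over $\Omega$. The discriminant of $P_B$ is $16\Delta_B$, where
$$
\Delta_B = A_1^2 + A_2BA_1 + A_2^2 + B^2 - 4 \in \Omega[A_1].
$$
This is a monic quadratic polynomial with discriminant $(A_2^2 - 4)(B^2 -
4) \neq 0$. Since $A_2 \neq 0$, the polynomials $\Delta_B$ and
$\Delta_{B'}$ are distinct. So none of $\Delta_B$, $\Delta_{B'}$,
$\Delta_B\Delta_{B'}$ is a square in $\Omega(A_1)$, and
\begin{equation}\label{E:B-2}
[\Omega(A_1 , m , m') : \Omega(A_1)] = 4.
\end{equation}

Now embed $\Omega(A_1)$ in $\Omega((\tau))$, where $\tau = A_1 - 2$. We
have
$$
P_B(m) \equiv -4(A_2 + B)m + A_2^2 - 4 \pmod{\tau}
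$$
as polynomials in $m$, and both coefficients on the right are nonzero.
By Hensel's Lemma, one root of $P_B$ is a unit of $\Omega[[\tau]]$. The
product of the roots is $(A_2^2 - 4)/\tau(\tau + 4)$, so the other root
lies in $\Omega((\tau))$ and has valuation $-1$. The same holds for
$P_{B'}$.

By (\ref{E:B-2}), there is an $\Omega(A_1)$-embedding of $\Omega(A_1 , m ,
m')$ in $\Omega((\tau))$ that sends $m$ to the root of $P_B$ of valuation
$-1$, and $m'$ to the unit root of $P_{B'}$. Units of $\Omega[[\tau]]$
are squares, so the embedding extends to $\Omega(A_1 , m , \kappa')$. The
image of $m$ has odd valuation, so $m$ is not a square in this field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:B-1}]
(i): Let $B \neq B'$, and let $\kappa , \kappa'$ and the automorphism
$\sigma$ be as in Lemma \ref{L:B-3}. Since $\sigma$ fixes $A_0, A_1,
A_2$, it extends to an automorphism of $\bar{k}(X)$ fixing $u_1, z_1,
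u_2, z_2, x, y$. The induced map on $H^3(\bar{k}(X))$ fixes
$\gamma_{\kappa'}$ and sends $\gamma_{\kappa}$ to $\gamma_{-\kappa}$. By
Lemma \ref{L:B-2} it does not fix $\gamma_{\kappa}$, and therefore
$\gamma_{\kappa} \neq \gamma_{\kappa'}$. So the symbols
$$
(u_1u_2 , x , \lambda_B) = \gamma_{\kappa_B} + \gamma_{\kappa_{B_0}}
$$
are pairwise distinct over $\bar{k}(X)$, hence over $K$. By (S1), the
$\lambda_B$ are pairwise distinct modulo $\Nrd(D^{\times})$. In
particular, $D$ is a division algebra.

\vskip1mm

(ii): The equations of the three curves show that $v(u_1)$, $v(u_2)$ and
$v(x)$ are even for every discrete valuation $v$ of $K$ trivial on $k$.
So $D$ is unramified at $v$. Let $\bar{D}^{(v)}$ be its residue algebra.
The residue of $(u_1u_2 , x , \lambda_B)$ at $v$ is $v(\lambda_B) \cdot
[\bar{D}^{(v)}]$, and we claim that it is zero.

By (S2) we may assume that $v$ corresponds to a prime divisor $Z$ of $X$,
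and that $v(\lambda_B) \neq 0$. For $\kappa \neq 0$, the polar divisor of
$z_2 - \kappa z_1$ is the sum of the four divisors $u_i = 0$ and $u_i =
\infty$, whatever $\kappa$ is. These cancel in $\lambda_B$. So $Z$ is a
zero of $z_2 - \kappa z_1$, where $\kappa$ is $\kappa_B$ or
$\kappa_{B_0}$. Then $Z = \Theta \times E'(A_0)$ for an integral curve
$\Theta \subset E(A_1) \times E(A_2)$. The functions $u_1 , u_2$ restrict
to nonzero elements of $k(\Theta)$, not both algebraic over $k$, that
satisfy $f_{\kappa^2} = 0$. Lemma \ref{L:B-1} shows that $\bar{D}^{(v)}$
is split, which proves the claim.

Thus, for each $v$, either $v(\lambda_B)$ is even or $\bar{D}^{(v)}$ is
split. In the first case $\lambda_B$ is a unit times a square, and
squares are reduced norms. In the second case $D \otimes_K K_v$ is split
by Hensel's Lemma, and every element of $K_v$ is a reduced norm.

\vskip1mm

(iii): Let $k$ be algebraically closed. The residue field of $v$ has
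transcendence degree at most $2$ over $k$. By (S4) and Hensel's Lemma,
every $5$-dimensional diagonal form over $K_v$ with unit coefficients is
isotropic. So the norm form of $D \otimes_K K_v$ represents every unit,
and (iii) follows from (ii).
\end{proof}

The next proposition completes the proof of Theorem B.

\begin{prop}\label{P:B-1}
The fields $\R$ and $\Q_p$ are admissible, and so is every algebraically
closed field of characteristic zero that is not algebraic over $\Q$.
\end{prop}
\begin{proof}
First let $k$ be algebraically closed. Take $A_0 = 5$, $A_2 = 1/3$, and
any transcendental $A_1$. A valuation of $k$ dominating the localization
of $\Z[1/A_1]$ at the ideal $(3 , 1/A_1)$ satisfies (\ref{E:P-3}), so (a)
holds. By (\ref{E:P-1}), $j(E(5))$ is not an integer, so $E(5)$ has no
complex multiplication. For each odd prime $\ell$, choose an isogeny
$E_{\ell} \to E(5)$ of degree $\ell$. The curves $E_{\ell}$ are pairwise
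non-isomorphic, as otherwise $E(5)$ would have an endomorphism of
nonsquare degree. Each $E_{\ell}$ has a point $R$ of order $8$ such that
$4R$ maps to $T$. So Lemma \ref{L:P-1}(i) gives an infinite set $\cB$
satisfying (b). Condition (c) is automatic.

\vskip1mm

Now let $k$ be $\R$ or $\Q_p$. For $q \in k$ with $0 < |q| < 1$, let
$\mathcal{E}_q$ be the Tate curve over $k$, uniformized by
$\bar{k}^{\times}/q^{\Z}$ (\cite{Si}, Ch.~V). We have $|j(\mathcal{E}_q)|
\sim |q|^{-1}$ as $q \to 0$. Fix $q$ such that $j(\mathcal{E}_{q^8})$ is
transcendental over $\Q$. For odd $n \geqslant 1$, the point $q^n \in
\mathcal{E}_{q^{8n}}(k)$ has order $8$. By Lemma \ref{L:P-1}(i), there is
$B_n \in k$ with $\mathcal{E}_{q^{8n}} \simeq E(B_n)$, where $q^{4n}$
corresponds to $T$. Set $A_0 = B_1$, which is transcendental over $\Q$.
The identity map of $\bar{k}^{\times}$ induces a $k$-isogeny
$\mathcal{E}_{q^{8n}} \to \mathcal{E}_{q^8}$ of degree $n$, and it takes
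$q^{4n}$ to $q^4$ modulo $q^{8\Z}$. So each $B_n$ satisfies (b).

We claim that $|B_n| \to \infty$. The curve $E'(B_n)$ is
$\mathcal{E}_{q^{4n}}$, so
$$
|j(E(B_n))| \sim |q|^{-8n} \quad \text{and} \quad |j(E'(B_n))| \sim
|q|^{-4n}.
$$
On a bounded subsequence, (\ref{E:P-1}) would force $B_n^2 \to 4$. Then
$|j(E'(B_n))|$ would have the order of magnitude of $|j(E(B_n))|^2$,
which is a contradiction.

Since $k^{\times}/{k^{\times}}^2$ is finite, infinitely many $B_n$ lie in
one class $d{k^{\times}}^2$. The conic $a^2 - 4 = db^2$ has the point $(2
, 0)$, hence uncountably many $k$-points. So we can choose $A_2 \in k$,
transcendental over $\Q(A_0)$, with $A_2^2 - 4 \in d{k^{\times}}^2$. Then
choose $A_1 \in k$ transcendental over $\Q(A_0 , A_2)$. A valuation of
$\bar{k}$ dominating the localization of $\Q[A_0 , 1/A_1 , 1/A_2]$ at the
ideal $(A_0 - 2 , 1/A_1 , 1/A_2)$ satisfies (\ref{E:P-3}), so (a) holds.

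Finally, with $m = \nu/4B$ and $e = 1/B$, the equation $P_B(m) = 0$
becomes
$$
\frac{A_1^2 - 4}{16}\,e^2\nu^2 - \frac{A_1A_2}{2}\,e\nu - \nu + A_2^2 - 4
= 0.
$$
For $e = 0$ it has the simple root $\nu = A_2^2 - 4$. By the Implicit
Function Theorem, for all small $e$ it has a root in the open set $(A_2^2
- 4){k^{\times}}^2 = d{k^{\times}}^2$. So if $B \in d{k^{\times}}^2$ is
large, then $P_B$ has a root that is a square in $k$. We take for $\cB$
the set of all sufficiently large $B_n$ in $d{k^{\times}}^2$.
\end{proof}

\section{Proof of Theorem A}\label{S:A}

Let $X$, $K$, $D$ and $\Lambda$ be as in Theorem \ref{T:B-1}, and put $s =
u_1u_2$, so that $D = (s , x)$. Note that $1 \in \Lambda$. Fix a type
other than $A_1$, and let $Y$ be as in Theorem A. We write $\mathcal{K} =
k(Y)$. Thus $\mathcal{K} = K(t)$ for type $C_n$ with $n$ odd, where $t$
is the coordinate on $\mathbb{G}_m$, and $\mathcal{K} = K$ otherwise. For
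$\lambda \in \Lambda$, define a Pfister form over $\mathcal{K}$ by
$$
\pi_{\lambda} = \pf{x , s , \lambda , t} \ \text{ for type } C_n, \ n
\text{ odd}, \qquad \pi_{\lambda} = \pf{x , s , \lambda} \ \text{
otherwise}.
$$
The $3$-fold forms $\pf{x , s , \lambda}$ are pairwise non-isometric, by
Theorem \ref{T:B-1} and (S1). Taking residue forms at $t = 0$, we see
that the $4$-fold forms are also pairwise non-isometric. We now attach a
simply connected $\mathcal{K}$-group $G_{\lambda}$ to each $\lambda$.

\vskip2mm

\noindent {\it Case 1: type $A_n$, $n \geqslant 2$.} Let $h_{\lambda}$ be
the hermitian form over $\mathcal{K}(\sqrt{x})/\mathcal{K}$ given by
$$
\langle 1 , -s , -\lambda \rangle \ \text{ for } n \text{ even}, \qquad
\langle 1 , -s , -\lambda , s\lambda \rangle \ \text{ for } n \text{ odd}.
$$
Add hyperbolic planes to reach rank $n + 1$, and let $G_{\lambda}$ be the
special unitary group of the result.

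\vskip1mm

\noindent {\it Case 2: type $C_n$, $n \geqslant 2$} (this includes
$B_2$). Let $h_{\lambda}$ be the hermitian form over $D \otimes_K
\mathcal{K}$, with its canonical involution, given by
$$
\langle 1 , -\lambda \rangle \ \text{ for } n \text{ even}, \qquad
\langle 1 , -t , -\lambda \rangle \ \text{ for } n \text{ odd}.
$$
Add hyperbolic planes to reach rank $n$, and let $G_{\lambda}$ be the
unitary group of the result.

\vskip1mm

\noindent {\it Case 3: the remaining types.} Let $G$ be the split simply
connected $\Q$-group of the given type. The standard inclusions of split
groups
$$
G_2 \subset \mathrm{Spin}_7 \subset \mathrm{Spin}_N \ \ (N \geqslant 7),
\qquad \mathrm{Spin}_8 \subset F_4 \subset E_6 \subset E_7 \subset E_8
$$
give an embedding $G_2 \hookrightarrow G$. The octonion algebra obtained
by doubling $D$ with parameter $\lambda$ has norm form $\pi_{\lambda}$. It
defines a class in $H^1(K , G_2)$, and we let $\xi_{\lambda}$ be its image
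in $H^1(K , G)$. Let $G_{\lambda}$ be the twist of $G$ by $\xi_{\lambda}$.

\vskip2mm

In every case, the $G_{\lambda}$ are inner forms of $G_1$.

\begin{lemma}\label{L:A-1}
There is an integer $r$, independent of $\lambda$, such that for every
field extension $L/\mathcal{K}$ the form $\pi_{\lambda}$ is isotropic over
$L$ if and only if $\mathrm{rk}_L\: G_{\lambda} \geqslant r$.
\end{lemma}
\begin{proof}
In Cases 1 and 2, let $r - 1$ be the number of hyperbolic planes that were
added; then $r \leqslant n$. If $x$ is a square in $L$ (Case 1) or $D$
splits over $L$ (Case 2), then $G_{\lambda}$ is split over $L$ and
$\pi_{\lambda}$ is isotropic, as required. Otherwise, $\mathrm{rk}_L\:
G_{\lambda}$ is $r - 1$ plus the Witt index of $h_{\lambda}$ over $L$. The
form $h_{\lambda}$ is isotropic exactly when its trace form $a \mapsto
h_{\lambda}(a , a)$ is. The trace form is a subform of $\pi_{\lambda}$ of
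more than half its dimension, so the assertion follows from (S3).

In Case 3, let $r$ be the absolute rank of $G$. If $\pi_{\lambda}$ is
isotropic over $L$, then the octonion algebra splits, and so does
$G_{\lambda}$. Conversely, suppose that $G_{\lambda}$ splits over $L$.
Since $G$ is split, every outer automorphism is represented over $L$, so
$\xi_{\lambda}$ becomes trivial in $H^1(L , G/Z)$, where $Z$ is the center
of $G$. Thus $\xi_{\lambda}$ comes from $H^1(L , Z)$. As $Z$ lies in a
split torus, $\xi_{\lambda}$ is trivial over $L$.

Each of the inclusions above takes a long root subgroup $\mathrm{SL}_2$ to
a long root subgroup $\mathrm{SL}_2$, so it has Rost multiplier $1$.
Hence the Rost invariant of $\xi_{\lambda}$ equals that of the octonion
algebra, which is $(x , s , \lambda)$ (\cite{GMS}, Part II, \S\S 7 and 9;
\cite{KMRT}, \S 31.B). This symbol therefore vanishes over $L$, and
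$\pi_{\lambda}$ is isotropic over $L$ by (S1).
\end{proof}

\begin{lemma}\label{L:A-2}
Let $v \in V(Y)$. Then $G_{\lambda}$ has good reduction at $v$. If $k$ is
algebraically closed, then over $\mathcal{K}_v$ the form $h_{\lambda}$ is
similar to $h_1$ in Cases 1 and 2, and $\xi_{\lambda}$ is trivial in
Case 3.
\end{lemma}
\begin{proof}
We work over $\mathcal{K}_v$. We first note that multiplying $\lambda$ by
a reduced norm $\nu$ from $D \otimes_K \mathcal{K}_v$ changes neither the
similarity class of $h_{\lambda}$ nor the class $\xi_{\lambda}$. In Case 2
we have $\langle -\lambda \rangle \simeq \langle -\nu\lambda \rangle$, and
in Case 3 the two octonion algebras are isomorphic. In Case 1 there is
nothing to prove if $x$ is a square. Otherwise, hermitian forms are
classified by their trace forms (\cite{Sc}, Ch.~10, \S 1). The trace form
of $\langle 1 , -s \rangle$ is the norm form of $D$, so $\nu\langle 1 , -s
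\rangle \simeq \langle 1 , -s \rangle$. This gives $h_{\nu\lambda} \simeq
\nu h_{\lambda}$ for $n$ even, and $h_{\nu\lambda} \simeq h_{\lambda}$ for
$n$ odd.

The restriction of $v$ to $K$ is either trivial or in $V(X)$. By Theorem
B(ii), we may therefore replace $\lambda$ by a unit. Multiplying $s$ and
$x$ by squares, we may assume that they are units too, and $t$ is a unit
when it occurs. Then the quadratic \'etale algebra, the quaternion
algebra, the hermitian form and the octonion algebra used to define
$G_{\lambda}$ all extend to nondegenerate structures over the valuation
ring. This ring contains $\Q$, so the embedding $G_2 \hookrightarrow G$ is
defined over it. Hence $G_{\lambda}$ extends to a reductive group scheme.

Now let $k$ be algebraically closed. If $Y = X$, then by Theorem B(iii) we
may replace $\lambda$ by $1$, and the second assertion follows. It remains
to treat type $C_n$ with $n$ odd. If $D$ splits over $\mathcal{K}_v$, all
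hermitian forms of a given rank are isometric. If not, consider the trace
form of $h_{\lambda}$. It has dimension $12$ and unit coefficients, and
the residue field of $v$ has transcendence degree $3$ over $k$. By (S4)
and Hensel's Lemma it is isotropic. So $h_{\lambda}$ is the sum of a
hyperbolic plane and a form of rank one, and all such forms are similar.
\end{proof}

\vskip1mm

{\it The conclusion of the proof of Theorem A.} Suppose that $G_{\lambda}
\simeq G_{\lambda'}$ over $\mathcal{K}$. By Lemma \ref{L:A-1}, the forms
$\pi_{\lambda}$ and $\pi_{\lambda'}$ are isotropic over the same
extensions of $\mathcal{K}$. By (S3) they are isometric, so $\lambda =
\lambda'$. Thus the groups $G_{\lambda}$, $\lambda \in \Lambda$, are
pairwise non-isomorphic. By Lemma \ref{L:A-2}, they have good reduction at
all $v \in V(Y)$, and for algebraically closed $k$ they are isomorphic to
$G_1$ over every $\mathcal{K}_v$. \hfill $\Box$

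\begin{cor}\label{C:A-1}
Let $k$ be an algebraically closed field of characteristic zero that is
not algebraic over $\Q$. The map {\rm (\ref{E:I-1})} has infinite kernel
for $G = \mathrm{SL}_{1,D}$ and $Y = X$. For each type other than $A_1$,
with $Y$ as in Theorem A, it has infinite kernel for the adjoint group
$\overline{G}_1$ of $G_1$.
\end{cor}
\begin{proof}
For any extension $L/K$ we have $H^1(L , \mathrm{SL}_{1,D}) =
L^{\times}/\Nrd((D \otimes_K L)^{\times})$, so the first assertion
restates parts (i) and (iii) of Theorem B. For the second, the similarity
class of $h_{\lambda}$, or the class $\xi_{\lambda}$, defines an element
of $H^1(\mathcal{K} , \overline{G}_1)$ that twists $G_1$ into
$G_{\lambda}$. These elements are pairwise distinct by Theorem A, and they
are trivial over every $\mathcal{K}_v$ by Lemma \ref{L:A-2}.
\end{proof}

\begin{remarks}\label{R:A}
1. The symbols of Theorem \ref{T:B-1} are unramified and stay distinct
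over $\bar{k}$. Consider the exact sequence
$$
H^3_{\text{\'et}}(X , \Z/2) \longrightarrow H^3_{nr}(k(X)/k , \Z/2)
\longrightarrow CH^2(X)/2
$$
of Bloch and Ogus \cite{BO}. Its first term is finite over $\bar{k}$, so
the image of $CH^2(X)/2$ in $CH^2(X_{\bar{k}})/2$ is infinite. This gives
an elementary proof that Chow groups modulo $2$ can be infinite (cf.\
\cite{To}, \cite{Di}), and the proof is valid over $\R$ and $\Q_p$.

\vskip1mm

2. Over an algebraically closed field, dimension $3$ is the least
possible. If $\dim Y \leqslant 2$, then Serre's Conjecture II holds over
$k(Y)$ (cf.\ \cite{dJHS}). An absolutely almost simple simply connected
group is then determined by its quasi-split inner form and its Tits
class. For groups with good reduction both are unramified, so they range
over finite sets. We do not know whether (*) can fail for curves or
surfaces over some other field of type (F).

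\vskip1mm

3. No finitely generated field is admissible, because an isogeny class of
elliptic curves over such a field is finite. So our construction does not
bear on the arithmetic analog of (*) (\cite{RR2}, Conj.~5.7). Nor do we
claim that the groups $G_{\lambda}$ have the same maximal tori. Theorem A
shows that in dimension $\geqslant 3$, a finiteness theorem for groups
with the same maximal tori over these geometric fields cannot be derived
from good reduction alone, or even from the isomorphism classes over all
the completions $k(Y)_v$.
\end{remarks}

\end{document}
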